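# The lamellar phase of the Ohta–Kawasaki functional

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the ground states of the Ohta–Kawasaki functional are exactly flat periodic lamellae when the interface width and the composition asymmetry are small. The result holds in every dimension, with thresholds independent of the system size. It covers both the diffuse-interface functional and its sharp-interface limit. In particular, it establishes the "lasagna" phase of the liquid drop model on an interval of densities.

## 1. Introduction

Let $T=\mathbb R^d/\Lambda$ be a flat torus, $m\in(-1,1)$, and $W(v)=\frac12(1-v^2)^2$. For $v$ with mean $m$, let $\Delta\varphi=v-m$ and set
$$E_\varepsilon(v)=\int_T\mathcal L,\qquad \mathcal L=\frac\varepsilon2|\nabla v|^2+\frac{W(v)}\varepsilon+|\nabla\varphi|^2\qquad(v\in H^1\cap L^4),$$
$$E_0(v)=\frac23|Dv|(T)+\int_T|\nabla\varphi|^2\qquad(v\in BV(T;\{\pm1\})).$$
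A coefficient $\gamma$ in front of the nonlocal term can be removed by a dilation, which replaces $\varepsilon$ by $\varepsilon\gamma^{1/3}$.

These energies model diblock copolymers and nuclear matter. They have long been expected to have a *lamellar phase*: a region of parameters around $m=0$ in which the ground states of arbitrarily large systems are one-dimensional and periodic [CPW, FLS].

### Previous results

- In one dimension, periodicity was proved by Müller [Mü] and Ren–Wei [RW].
- In higher dimensions, Alberti–Choksi–Otto [ACO] and Spadaro [Sp] proved uniform distribution of energy. Lamellae minimize $E_0$ when the nonlocal term is weak [ST] or the domain is thin [MS].
- Daneri, Kerschbaum and Runa proved stripe formation for other, rapidly decaying interactions. They treat diffuse interfaces and volume constraints in anisotropic models [DKR, DR1, DR2], and sharp interfaces in isotropic ones [DR3].
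- The best previous result for the present problem is due to Reggiani [Re]. By a Fourier comparison argument, he proved that lamellae minimize $E_0$ on compatible tori when $m=0$ and $2\le d\le7$. He also treats Yukawa interactions.

Thus, to my knowledge, the conjecture was known only at the point $(\varepsilon,m)=(0,0)$. We prove it in a full neighbourhood of that point, in all dimensions.

### The result

For a unit vector $\nu$, put $P_\nu=I-\nu\otimes\nu$. Lifting functions to $\mathbb R^d$, we measure local deviation from one-dimensionality by
$$X_R(z)=\min_{|\nu|=1}\|P_\nu\nabla\varphi\|^2_{H^1(B_R(z))},\qquad X=X_1 .$$

**Theorem 1.** For each $d\ge2$ there are $\delta_d,C>0$ with the following property. Let $0\le\varepsilon\le\delta_d$ and $|m|\le\delta_d$. There is a nonconstant periodic function $V$ on $\mathbb R$, with mean $m$, minimal period $p$ and energy per unit length $e$, such that on every flat torus:

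1. $E_\varepsilon(v)\ge e|T|$ for every $v$ with mean $m$.
2. Equality holds if and only if $v(x)=V(x\cdot\nu+s)$ for some $s\in\mathbb R$ and some unit vector $\nu$ with $\nu\cdot\Lambda\subset p\mathbb Z$.
3. Every minimizer satisfies $\int_T\min(1,X)\le C\,(E_\varepsilon(v)-e|T|)$.

For $\varepsilon=0$ we have $e=(1-m^2)^{2/3}$ and $p=4/e$, and $V$ has two jumps per period.

On a cubic torus of side $L\in p\mathbb N$, all minimizers are therefore exact lamellae. For any other large $L$, a slightly dilated $V$ has energy density $e+O(L^{-2})$. Hence $e$ is the thermodynamic ground state energy, and $\min(1,X)$ has average $O(L^{-2})$ for minimizers.

Rescaling the case $d=3$, $\varepsilon=0$ gives the following.

**Corollary.** For $|2\varrho-1|\le\delta_3$, the liquid drop model with background density $\varrho$, normalized as in [FLS], has ground state energy per unit volume
$$(9\pi/2)^{1/3}\big(\varrho(1-\varrho)\big)^{2/3}.$$
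The only periodic configurations attaining it are equally spaced parallel slabs.

The constant $\delta_d$ is not explicit, and we do not locate the boundary of the lamellar phase.

### Method

Our argument resembles in outline the scheme that Choksi and Peletier [CP, Section 5] used for droplets at vanishing volume fraction. They subtract the optimal energy of a cell problem and write the excess as nonnegative terms plus a lower-order interaction. They control stray mass by its perimeter, and use a second blow-up to turn compactness into an estimate at the optimal rate.

Here the cell is half a lamellar period. The new ingredient is an exact calibration that is a *cubic polynomial in $v$*. It decomposes the excess into a nonnegative defect and one remainder, which we show is a small fraction of the defect.

We borrow Hamilton–Jacobi subsolutions, vector fields depending on $\nabla\varphi$ in the spirit of Jin–Kohn [JK], the saddle-splay null Lagrangian of liquid crystals, and De Giorgi's excess-decay argument.

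Besides standard elliptic estimates, we use the Modica–Mortola theorem [Mo, St]. As $\varepsilon\to0$, sequences with $\int(\frac\varepsilon2|\nabla v|^2+W/\varepsilon)$ bounded are precompact in $L^1_{\rm loc}$, with limits in $BV(\{\pm1\})$. These energies Γ-converge to $\frac23|Dv|$. Recovery sequences can be taken smooth, with the same mean and with $|v|\le2$.

**Conventions.** In Sections 2–6, $\varepsilon>0$ and $|m|$ are small. Limits and $o(1)$ refer to $(\varepsilon,m)\to(0,0)$. All estimates are uniform in the torus and the configuration. Polynomials in $v$ are estimated coefficientwise and evaluated only for $|v|\le2$. We write $u=v-m$.

## 2. The optimal cell

**Lemma 2.** Critical points of $E_\varepsilon$ on a torus of any dimension are smooth and satisfy $|v|\le2$.

*Proof.* The equations are $\varepsilon\Delta v=W'(v)/\varepsilon-\mu$ and $\Delta\mu=2u$. Testing with truncated powers of $v$ shows that $v\in L^q$ implies $v\in L^{3q}$. Smoothness follows.

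Let $f(s)=W'(s)/\varepsilon-2(s-m)-\varepsilon s$. At a maximum of $\mu-\varepsilon v$, the equations give $\mu-\varepsilon v\le f(v)$. If $s_0=\max v\ge2$, then $f(s)\le f(s_0)$ for all $s\le s_0$, so $\mu-\varepsilon v\le f(s_0)$ everywhere. But at a maximum of $v$ we have $\mu-\varepsilon v\ge f(s_0)+2(s_0-m)$, a contradiction. The lower bound is symmetric. ∎

**Lemma 3.** Let $a_0=(1-m^2)^{1/3}$. Let $V\in BV_{\rm loc}(\mathbb R;\{\pm1\})$ and $\beta$ be $L$-periodic, with $\beta'=V-m$. Over one period,
$$\tfrac23|DV|+\int\beta^2\ge a_0^2L .$$
Equality holds exactly when $\beta$ is the sawtooth oscillating between $\pm a_0$, whose period is $4/a_0^2$.

*Proof.* Let $g(s)=\int_0^s(a_0^2-r^2)_+\,dr$, so that $|g|\le\frac23a_0^3$. Since $\beta'^2=a_0^3-2m\beta'$,
$$\tfrac23a_0^3|DV|\ge-\int g(\beta)\,dV=\int g'(\beta)\beta'^2=a_0^3\int(a_0^2-\beta^2)_+ .$$
This gives the bound. Equality forces $|\beta|\le a_0$ everywhere and $|\beta|=a_0$ at each jump. The sawtooth attains equality. ∎

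Now minimize
$$\frac1\ell\int_0^\ell\Big(\frac\varepsilon2V'^2+\frac{W(V)}\varepsilon+\beta^2\Big),\qquad U=V-m,\quad\beta(x)=\int_0^xU,$$
over $\ell\in[1,3]$ and $V\in H^1(0,\ell)$ with $\beta(\ell)=0$. Fix a minimizer and call the minimum $e$.

By Modica–Mortola and Lemma 3, we have $e\to1$ and $\ell\to2$, and the local part of the integral tends to $4/3$. After a reflection, $\beta\to1-|x-1|$ uniformly. The Euler–Lagrange equations are
$$\varepsilon V''=W'(V)/\varepsilon-\mu,\qquad\mu'=2\beta,\qquad V'(0)=V'(\ell)=0. \tag{1}$$

Stationarity under dilation gives $\int\varepsilon V'^2=2\int\beta^2$, and integration by parts gives $\int\mu U=-2\int\beta^2$. These identify the constant in the first integral:
$$\frac\varepsilon2V'^2-\frac{W(V)}\varepsilon-\beta^2+\mu U=-e. \tag{2}$$
They also show that $\Sigma(x)=\int_0^x(\varepsilon V'^2+\mu U)$ vanishes at $\ell$.

Extend $V,\mu$ evenly and $\beta,\Sigma$ oddly about $0$ and $\ell$, and put $p=2\ell$. Lemma 2 gives $|V|\le2$. By (2), $\mu U$ is bounded in $L^1$. Since $\mu'$ is bounded, so is $\mu$. Hence
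$$(\varepsilon V')^2=(1-V^2)^2+O(\varepsilon).$$

For fixed small $\eta$, each component of $\{|V|<1-\eta\}$ in $[0,\ell]$ is therefore a complete monotone transition, costing nearly $4/3$. So there is exactly one. Let $x_*$ be the point where $V=m$. Then $x_*\to1$ and $V(x_*-\varepsilon\tau)\to\tanh\tau$ locally uniformly. The function $\beta$ increases to $a:=\beta(x_*)\to1$ and then decreases.

Put $t_x=|x-x_*|+\varepsilon$ and $\omega=V^2-1-\varepsilon V'$. Equation (1) becomes
$$\varepsilon V'=V^2-1-\omega,\qquad\varepsilon\omega'+2V\omega=\varepsilon\mu. \tag{3}$$

**Lemma 4.**

(a) On $[0,\ell]$,
$$|V'|\le\frac C{t_x},\quad|V''|\le\frac C{t_x^2},\quad|\mu|\le Ct_x,\quad|\omega|\le C\varepsilon t_x,\quad|\omega'|\le C\varepsilon,\quad|\omega''|\le C.$$

(b) In $C^\infty_{\rm loc}(-1,1)$, we have $(V,\mu)(x)\to(1,x^2-1)$ and $(V,\mu)(\ell-x)\to(-1,1-x^2)$.

(c) With $x=x_*-\varepsilon\tau$, in $C^\infty_{\rm loc}(\mathbb R)$,
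$$V\to\tanh\tau,\quad\frac{a-\beta}\varepsilon\to\log\cosh\tau,\quad\frac\mu\varepsilon\to-2\tau,\quad\frac\omega{\varepsilon^2}\to\Omega:=-2I(\tau)\cosh^2\tau,$$
where $I(\tau)=\int_\tau^\infty s\operatorname{sech}^2s\,ds$.

*Proof.* For $-1+\eta\le x'\le x\le x_*$ we have
$$\exp\Big(-\frac2\varepsilon\int_{x'}^xV\Big)\le C\exp\Big(-\frac{x-x'}\varepsilon\Big).$$
Thus $\varepsilon\partial_x+2V$ is exponentially damped when integrated towards $x_*$, and $\varepsilon\partial_x-2V$ when integrated away from it. The same holds to the right of $x_*$. We argue on the left, shrinking the interval slightly at its left end as needed.

(a) Integrate the equation for $\omega$ towards $x_*$ from both sides and equate the results. This gives $\int\mu\,\mathcal K=O(\exp(-c/\varepsilon))$, with a positive kernel satisfying $\int\mathcal K\ge c\varepsilon$ and $\int|x-x_*|\mathcal K\le C\varepsilon^2$. Hence $\mu(x_*)=O(\varepsilon)$. The bounds on $\mu$ and $\omega$ follow.

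Next, $\varepsilon(1-V)'=(1+V)(1-V)+\omega$ gives $|1-V|\le C\exp(-t_x/2\varepsilon)+C\varepsilon t_x$. So $|V'|\le C/t_x$. Then
$$\varepsilon\omega''+2V\omega'=\varepsilon\mu'-2V'\omega=O(\varepsilon)$$
bounds $\omega'$ and $\omega''$. Finally, $\varepsilon V''-2VV'=-\omega'$ gives $|V'|\le C\varepsilon^{-1}\exp(-t_x/\varepsilon)+C\varepsilon$, and hence the bound on $V''$.

(b) On compact subsets of $(-1,1)$, both $\omega$ and $V-1$ are $O(\varepsilon)$. Suppose the same holds for their derivatives of order less than $j$. By (3), their $j$-th derivatives are bounded. Differentiating (3) $j$ times and using the damping gives first $\omega^{(j)}=O(\varepsilon)$ and then $V^{(j)}=O(\varepsilon)$. The limit of $\mu$ follows from $\mu'=2\beta$ and $\mu(x_*)\to0$.

(c) By (a), (1) and (3), the rescaled functions have smooth subsequential limits. These satisfy $\mu/\varepsilon\to\mu_*-2\tau$ for a constant $\mu_*$, and
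$$(\Omega\operatorname{sech}^2\tau)'=(2\tau-\mu_*)\operatorname{sech}^2\tau,\qquad|\Omega|\le C(1+|\tau|).$$
Integration over $\mathbb R$ gives $\mu_*=0$ and then the formula for $\Omega$. ∎

## 3. A cubic calibration

For $0\le\rho<a$, let $x_+<x_*<x_-$ be the solutions of $\beta=\rho$ in $[0,\ell]$. Put
$$V_\pm(\rho)=V(x_\pm),\qquad\Pi=(v-V_+)(v-V_-).$$
For $\rho\ge a$ put $\Pi=u^2$. For all $\rho\ge0$ write
$$t=|a-\rho|+\varepsilon,\qquad r=(a-\rho)/\varepsilon .$$

For $\rho<a$, let $S(\cdot,\rho)$ be the polynomial of degree at most three with
$$S(V_\pm,\rho)=\Sigma(x_\pm),\qquad S_v(V_\pm,\rho)=\varepsilon V'(x_\pm).$$
Denote its cubic coefficient by $h(\rho)/3$. Define
$$N(v,\rho)=\frac{W(v)}\varepsilon+\rho^2-e-\frac{S_v^2}{2\varepsilon}-uS_\rho .$$

Differentiating $S(V,\beta)=\Sigma$ gives $S_\rho(V,\beta)=\mu$. Hence $N(V,\beta)=0$ by (2). By (1),
$$N_v(V,\beta)=W'(V)/\varepsilon-\mu-\frac d{dx}S_v(V,\beta)=0 .$$
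So $N$ is a quartic in $v$ with two double roots:
$$N=A(\rho)\,\Pi^2,\qquad A=\frac{1-h^2}{2\varepsilon}-\frac{h'}3. \tag{4}$$
Its positivity reduces to that of the single function $A$.

Let $c_*=\Sigma(x_*)-(m^3/3-m)$ and $\tilde S=S-(v^3/3-v)-c_*$.

**Lemma 5.**

(a) $S$ extends to a smooth odd function of $\rho$ near $0$. For each $\eta>0$, we have $S\to\frac12(3\rho-\rho^3)(v^3/3-v)$ and $V_\pm\to\pm1$ in $C^\infty[0,1-\eta]$.

(b) As functions of $r$, the polynomials $\tilde S/\varepsilon^2$ and $\Pi$ converge in $C^\infty[0,R]$ for every $R$. The limit of $\tilde S/\varepsilon^2$ is odd in $v$.

(c) On $[0,a]$, $|\partial_\rho^j\tilde S|\le Ct^{2-j}$ for $j=0,1,2$, and $|\Pi_\rho|\le C/t$. Also $c_*\to0$.

(d) $A\ge ct^2/\varepsilon$ on $[0,a]$, and $1-h(a)^2\ge c\varepsilon^2$.

*Proof.* Part (a) follows from Lemma 4(b) and the reflection symmetries.

The polynomial $\tilde S$ interpolates the values $\tilde\Sigma(x)=\int_{x_*}^x(\mu U-\omega V')$ and the slopes $-\omega(x)$. With $\Theta=V_+-V_-$, the error formula for the trapezoidal rule gives
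$$\frac{(1-h)\Theta^3}6=\int_{x_+}^{x_-}(\omega V'-\mu U)+\frac\Theta2\big(\omega(x_+)+\omega(x_-)\big). \tag{5}$$

(b) By Lemma 4(c), $\alpha=\operatorname{sign}(\tau)\sqrt r$ is a smooth coordinate along the profile and converges smoothly. The two nodes correspond to $\pm\alpha$.

The right side of (5), divided by $\varepsilon^2$, is a smoothly convergent odd function of $\alpha$. Its derivative at $0$ vanishes because $U(x_*)=0$. The function $\Theta$ is odd and has a simple zero, also in the limit. Therefore $(1-h)/\varepsilon^2$ is a smoothly convergent even function of $\alpha$, and so a smoothly convergent function of $r=\alpha^2$.

The other coefficients are obtained from this one by first divided differences and averages over the two nodes. They have the same property, as do the coefficients of $\Pi$. The limit is odd in $v$ because the limiting values are odd and the limiting slopes are even.

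(c) For $r\le1$ use (b). For $r\ge1$ we have $|U(x_\pm)|\ge c$, $\Theta\ge c$ and $t_{x_\pm}\asymp t$. The bounds then follow from Lemma 4(a) and $dx_\pm/d\rho=1/U(x_\pm)$. Evaluating at $v=0$, $\rho=1-\eta$ and using (a) gives $|c_*|\le C\eta^2+o(1)$ for every $\eta$.

(d) For $\rho\ge\frac12$ we have $-\mu U\ge|x-x_*||U|-C\varepsilon$ on $[x_+,x_-]$. Thus (5) gives $1-h\ge ct^2$ whenever $r\ge R$, for a large fixed $R$. By (c), $|1-h|\le Ct^2$ and $|h'|\le Ct$. Enlarging $R$, we obtain $A\ge ct^2/\varepsilon$ on $[1-\eta,a-R\varepsilon]$ for a small fixed $\eta$. On $[0,1-\eta]$ the bound follows from (a).

For $0\le r\le R$ we compute the limit. Write $r=\log\cosh\tau$, $V=\tanh\tau$, $h_2=\lim(1-h)/\varepsilon^2$ and $J=h_2V^3/3$. Differentiate the limit of (5) in $\tau$ and use $\Omega'=2V\Omega+2\tau$. This gives
$$J'=2\tau V+V^2\Omega=2f(\tau)\sinh^2\tau,\qquad f=\frac\tau{\sinh\tau\cosh\tau}-I(\tau).$$
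Here $f'=(\tanh\tau-\tau)/\sinh^2\tau<0$ and $f(\infty)=0$. So $f$ is positive and decreasing on $[0,\infty)$. Consequently
$$3J-VJ'\ge2f\Big(3\int_0^\tau\sinh^2s\,ds-\frac{\sinh^3\tau}{\cosh\tau}\Big)=2f\int_0^\tau\frac{\sinh^4s}{\cosh^2s}\,ds\ge\frac25fV^5 .$$
It follows that, uniformly on $[0,R]$,
$$\frac A\varepsilon\to h_2-\frac13\frac{dh_2}{dr}=\frac{3J-VJ'}{V^5}\ge\frac25f>0 .$$
Finally, $h_2(0)=2f(0)>0$. ∎

### Extension to $\rho>a$

Using left derivatives at $a$, define
$$G(v)=S_\rho(v,a)-\tfrac13h'(a)u^3,\qquad\Psi(v)=\varepsilon^{-1}\big(uG-S_v(v,a)G'\big),\qquad\lambda=\Psi'(m).$$

By Lemma 5(b), $S_\rho(\cdot,a)/\varepsilon$ tends to an odd cubic. Its linear coefficient is $-2$, because $S_\rho(V,\beta)/\varepsilon=\mu/\varepsilon\to-2\tau$. Hence $G/\varepsilon\to-2v$, $\Psi\to-2$ and $\lambda\to0$.

Also, (4) gives $N_\rho(m,a)=0$, which says that $\Psi(m)=-2a$. Thus
$$\Psi=-2a+\lambda u+o(1)u^2 .$$

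For $\rho>a$, put $y=1-\exp(r)\in(0,1)$ and
$$S(v,\rho)=S(v,a)+\varepsilon yG(v)+\tfrac12\varepsilon^2\lambda y^2 .$$
Then $S$ is continuous, $S_\rho$ jumps at $a$ by a multiple of $u^3$, and
$$\tilde S=O(\varepsilon^2),\qquad\partial_\rho^j\tilde S=O(\varepsilon^{2-j}\exp r)\quad(j=1,2). \tag{6}$$
Substituting in the definition of $N$ and using (4) at $a$ gives
$$N=\frac{1-h(a)^2}{2\varepsilon}u^4+\rho^2-a^2+\varepsilon y\Psi-\varepsilon\lambda y(1-y)u-\frac\varepsilon2y^2G'^2 .$$
Therefore
$$N\ge c\varepsilon u^4+2a\varepsilon(|r|-y)+(\rho-a)^2-o(\varepsilon)(yu^2+y^2).$$
Since $|r|-y\ge c|r|y\ge cy^2$, we have proved
$$N\ge\begin{cases}c\,t^2\Pi^2/\varepsilon,&\rho\le a,\\ c\varepsilon(u^4+|r|y)+(\rho-a)^2,&\rho>a.\end{cases} \tag{7}$$

### The coefficient of curvature

In higher dimensions, the function $k=\rho S_\rho-S$ will multiply a mean curvature. We decompose it using
$$\mathcal T=\varepsilon^{-1}S_v\,\partial_v+u\,\partial_\rho ,$$
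which acts as $d/dx$ along the profile $(V,\beta)$.

Put $\bar\rho=\min(\rho,1)$. Fix a smooth $\theta$ with $\theta=0$ on $[0,\frac14]$ and $\theta=1$ on $[\frac12,\infty)$. Let $K_1=\varepsilon\theta(\rho)(1-v^2)/6$. Divide the cubic $k-\mathcal TK_1$ by $\Pi$:
$$k-\mathcal TK_1=\Pi Y+\kappa_1(\rho)u+\kappa(\rho),$$
where $Y$ is affine in $v$. With $K=K_1+\int_0^\rho\kappa_1$, this reads
$$k=\mathcal TK+\Pi Y+\kappa(\rho). \tag{8}$$

**Lemma 6.** Uniformly in $\rho$,
$$\kappa_1=(\tfrac23+o(1))\bar\rho^3,\qquad\kappa=o(1)\bar\rho^3,\qquad|\Pi Y|\le C\bar\rho^3\sqrt{\varepsilon N}.$$
The function $\kappa$ is Lipschitz with a uniform constant. Moreover:

- $\kappa/\rho^3\to0$ in $C^1[0,1-\eta]$ for each $\eta>0$;
- as a function of $r$, $\kappa\to0$ in $C^\infty[0,R]$ for each $R$;
- $|\kappa(\rho)-\kappa(a)|\le C\varepsilon y$ for $\rho>a$.

*Proof.* By Lemma 5(a), including the oddness in $\rho$, the polynomial $(k-\mathcal TK_1)/\rho^3$ converges smoothly on $[0,1-\eta]$. Its limit is $v-v^3/3$ plus a multiple of $v^2-1$. So the limiting remainder on division by $\Pi$ is $\frac23v$.

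For $\rho\ge\frac12$ we have exactly
$$k-\mathcal TK_1=\tfrac23v-c_*+\big(\rho\tilde S_\rho-\tilde S+\tfrac13v\tilde S_v\big).$$
By Lemma 5 and (6), the bracket is $O(t)$ for $\rho\le a$ and $O(\varepsilon)$ for $\rho>a$. It has bounded $\rho$-derivative on each side of $a$. As a function of $r\in[0,R]$, it is $O(\varepsilon)$ in every $C^j$. Its jump at $a$ is divisible by $\Pi=u^2$, so $\kappa$ is continuous.

Since $|\Pi_\rho|\le C/t$ and $\eta$ is arbitrary, the claims on $\kappa_1$ and $\kappa$ follow. We also get $|Y|\le Ct\bar\rho^3$ for $\rho\le a$ and $|Y|\le C\varepsilon$ for $\rho>a$. Now use (7). ∎

## 4. Decomposition of the excess energy

In Sections 4–6, $v$ is smooth on $T$, with mean $m$ and $|v|\le2$. Put
$$b=\nabla\varphi,\quad\rho=|b|,\quad n=b/\rho,\quad M=D^2\varphi,\quad H=\operatorname{div}n,\quad\xi=\nabla v-\varepsilon^{-1}S_vn .$$
Define the defect by
$$\mathfrak d=\varepsilon|\xi|^2+N(v,\rho)+\rho\bar\rho^3|\nabla n|^2,\qquad D=\int_T\mathfrak d,\qquad D_z=\int_{B_4(z)}\mathfrak d .$$

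On $\{b=0\}$ we set $n=0$ and $\nabla n=0$. Almost everywhere on that set, $u=0$ and $\nabla v=0$. On $\{\rho=a\}$ we have $\nabla\rho=0$ almost everywhere, and we use left derivatives in $\rho$. With these conventions the identities below hold almost everywhere.

**Proposition 7.** $\displaystyle E_\varepsilon(v)-e|T|\ge cD+\int_T\kappa(\rho)H.$

*Proof.* Let $Z_n=Hn-\partial_nn=(ub-Mb)/\rho^2$, where $\partial_n=n\cdot\nabla$. We have
$$\nabla\rho=Mn=un-\rho Z_n. \tag{9}$$
The fields $Sn$ and $KZ_n$ are Lipschitz, since $S$ is odd in $\rho$ and $K_\rho=O(\rho^3)$ near $0$. Completing the square gives
$$\mathcal L-e=\operatorname{div}(Sn)+\frac\varepsilon2|\xi|^2+N+kH. \tag{10}$$

Let $\mathrm{II}=P_nMP_n/\rho$. Then $\operatorname{div}Z_n=H^2-|\mathrm{II}|^2$ and $|\nabla n|^2=|\mathrm{II}|^2+|\partial_nn|^2$. Using (9),
$$(\mathcal TK)H=\operatorname{div}(KZ_n)+K|\mathrm{II}|^2+(\rho K_\rho-K)H^2+\rho K_\rho|\partial_nn|^2-K_v\,\xi\cdot Z_n .$$

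Let $K^0=\frac23\int_0^\rho\min(s,1)^3ds$. By Lemma 6, $K=(1+o(1))K^0$ and $K_\rho=(1+o(1))K^0_\rho$. Also
$$\tfrac14\rho K^0_\rho\le K^0\le\rho K^0_\rho,\qquad H^2\le(d-1)|\mathrm{II}|^2 .$$
So the three quadratic terms sum to at least $c\rho\bar\rho^3|\nabla n|^2$.

Finally, $K_v$ is $O(\varepsilon)$ and vanishes for $\rho\le\frac14$. With Lemma 6 this gives
$$|K_v\,\xi\cdot Z_n|+|\Pi YH|\le C\sqrt\varepsilon\,\mathfrak d .$$
Insert (8) into (10) and integrate. ∎

The remainder $\int\kappa H$ is linear in the curvature, while $D$ is quadratic. We will nevertheless show that it is $o(1)D$.

## 5. Local rigidity

Fix a smooth, odd, nondecreasing $\chi$ with $\chi'(0)>0$ and $\chi=1$ on $[\frac12,\infty)$. Let $\sigma$ be the odd $4$-periodic function equal to $1-|s-1|$ on $[0,2]$. A *sawtooth field* is a field $\sigma(x\cdot\nu+s)\nu$ with $|\nu|=1$.

**Lemma 8.** Consider a sequence of configurations with $(\varepsilon,m)\to0$ and $D_0\to0$. Along a subsequence:

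(a) $\int_{B_3}\mathcal L\le C$, and $b$ converges to a sawtooth field $b_\infty$ in $W^{1,q}(B_3)$ for all $q<\infty$.

(b) On each ball $O\Subset B_3\cap\{|b_\infty|<1\}$, we have $\|v-V_\pm(\rho)\|^2_{L^2(O)}\le C_OD_0$, where the sign is that of $\operatorname{div}b_\infty$.

*Proof.* We have $|S|\le C$ and $|kH|\le C\bar\rho^3|\nabla n|\le C(1+\mathfrak d)$. Testing (10) with a cutoff therefore bounds the energy locally in $B_4$. By Modica–Mortola and interior elliptic estimates, $v\to v_\infty\in\{\pm1\}$ in $L^q_{\rm loc}$ and $b\to b_\infty$ in $W^{1,q}_{\rm loc}$. By (7), $|b_\infty|\le1$.

Let $O$ be as in (b). There $N\ge c\Pi^2/\varepsilon$. On $O\cap\{|v|\le\frac12\}$ this gives $|\nabla v|\le|\xi|+C/\varepsilon\le C\mathfrak d$. Thus
$$\int_O|\nabla\chi(v)|\le CD_0,$$
and $v_\infty$ is constant on $O$, say equal to $1$. The function $1-\chi(v)$ vanishes on at least half of $O$. Poincaré's inequality then gives $|O\cap\{v\le0\}|\le CD_0$. Where $v>0$ we have $|v-V_+|\le C|\Pi|$. This proves (b).

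It remains to identify $b_\infty$. Where $b_\infty\ne0$, its direction $\nu$ is locally constant, because $D_0\to0$. Since $b_\infty$ is a gradient, its modulus depends locally only on $x\cdot\nu$. The slope is $v_\infty=\pm1$, and it is locally constant where the modulus is below $1$. Hence the modulus is locally of the form $1-|x\cdot\nu-s|$.

Near a zero of $b_\infty$, the function $v_\infty$ is constant, so $b_\infty$ is analytic and not identically zero. It agrees with an affine piece of a sawtooth field on an open set, and hence near that zero.

So $b_\infty$ is locally a sawtooth field everywhere. Two sawtooth fields that agree on an open set coincide, which proves (a). ∎

Call $z$ *$\delta$-good* if $D_z\le\delta$. By Lemma 8, if $\delta$, $\varepsilon$ and $|m|$ are small enough, then at good points $b$ is as close as we wish to a sawtooth field in $C^0\cap H^1(B_3(z))$. On $B_3(z)$ we then have
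$$\rho\le2,\quad\|M\|_{L^q}\le C_q,\quad|\{|v|\le\tfrac12\}|\le C\varepsilon,\quad\int|\nabla\chi(v)|\le C. \tag{11}$$
Since $\int_TD_z\,dz=|B_4|D$, the points that are not good have measure at most $CD/\delta$.

**Proposition 9.** $\displaystyle\int_T\min(1,X)\le CD.$

*Proof. Step 1: excess decay.* We claim that for each $\eta>0$ there are $\delta$ and $C_\eta$ such that
$$X_1(z)\le\eta X_2(z)+C_\eta D_z\qquad\text{whenever }\varepsilon,|m|,D_z\le\delta. \tag{12}$$

Otherwise there is a sequence as in Lemma 8 with $X_1>\eta X_2$ and $D_0/X_2\to0$, where $z=0$. Lemma 8 gives $X_2\to0$. Rotate so that the optimal direction for $X_2$ is a fixed vector $\nu$. Then $b_\infty=\sigma_\infty\nu$ with $\sigma_\infty=\sigma(x\cdot\nu+s)$. Put
$$b_\nu=b\cdot\nu,\qquad w=P_\nu b/\sqrt{X_2}.$$
Along a subsequence, $w\rightharpoonup w_\infty$ in $H^1(B_2)$.

On compact subsets of $\{\sigma_\infty\ne0\}$,
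$$|\nabla(w/b_\nu)|\le C|\nabla n|/\sqrt{X_2}\to0\quad\text{in }L^2 .$$
So $w/b_\nu$ converges there in $H^1_{\rm loc}$ to a locally constant vector $c_0\perp\nu$. Since $b_\nu$ converges in every $W^{1,q}$, we get $w\to c_0\sigma_\infty$ strongly in $H^1_{\rm loc}$ on this set.

On a ball $O\Subset B_2\cap\{|\sigma_\infty|<1\}$,
$$\Delta(P_\nu b)=P_\nu\nabla v=P_\nu\nabla\big(v-V_\pm(\rho)\big)+V_\pm'(\rho)P_\nu Mn .$$
Here $V'_\pm\to0$ and $\|P_\nu M\|_{L^2}\le\sqrt{X_2}$. With Lemma 8(b), this gives $\Delta w\to0$ in $H^{-1}(O)$. So $w_\infty$ is harmonic on $O$, and Caccioppoli's inequality gives strong $H^1_{\rm loc}$ convergence there.

Near each of its zero planes $\sigma_\infty$ is affine, so harmonicity forces $c_0$ to be the same on both sides. Thus $c_0$ is a single constant vector, and $w-c_0b_\nu\to0$ in $H^1(B_1)$. Let $\nu'$ be the unit vector parallel to $\nu+\sqrt{X_2}\,c_0$. Then
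$$P_{\nu'}b=\sqrt{X_2}\,P_{\nu'}(w-c_0b_\nu).$$
Hence $X_1=o(X_2)$, a contradiction.

*Step 2: absorption.* Cover $B_2$ by finitely many balls $B_{1/2}(z_i)$ with $z_i\in B_2$. At a good point $z$, the integral of $|b|^2$ over any ball of radius $\frac12$ in $B_3(z)$ is bounded below. Also
$$|P_\nu-P_{\nu'}|\,|b|\le C(|P_\nu b|+|P_{\nu'}b|).$$
Comparing the optimal directions on overlapping balls gives $X_2(z)\le C\sum_iX(z+z_i)$, with $C$ independent of $\eta$. Each $X(z+z_i)$ is at most $1$ if $\delta$ is small.

By (12), for every $z$, good or not,
$$\min(1,X(z))\le C\eta\sum_i\min(1,X(z+z_i))+C_\eta'D_z .$$
Integrate over $T$ and fix $\eta$ small. ∎

## 6. The remainder

We first show that $\kappa(\rho)n$ is almost a gradient.

**Lemma 10.** There is a Lipschitz function $F(v,\rho)$, with $F=o(1)$ uniformly, such that at good points
$$\int_{B_1(z)}\big|\nabla[F(v,\rho)]-\kappa(\rho)n\big|\le o(1)\sqrt{D_z}.$$

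*Proof. Step 1: construction.* For $\rho<a$, define $F=F_0(\rho)+F_1(\rho)\chi(v)$ by
$$F(V_\pm,\rho)=f_\pm(\rho):=\int_{x_*}^{x_\pm}\kappa(\beta(x))\,dx .$$
Differentiation along the profile shows that $\mathcal TF-\kappa$ vanishes at $v=V_\pm$. For $\rho>a$, set $F=F(v,a)+\varepsilon yF_\rho(v,a)$.

Let $\Gamma=|\Pi|$ for $\rho\le a$ and $\Gamma=u^2+y$ for $\rho>a$. Let $\mathbf 1$ denote the indicator of $\{|v|\le\frac12\}$. We claim that $F=o(1)$ and
$$|F_v|\le o(1)\mathbf 1,\qquad|F_\rho|\le o(1)\bar\rho^3,\qquad|\mathcal TF-\kappa|\le o(1)\big(\Gamma+\mathbf 1\sqrt{N/\varepsilon}\big). \tag{13}$$
Fix $R$ so that $\pm V_\pm\ge\frac34$ for $r\ge R$. There are three ranges.

*For $r\ge R$*, we have $F_0=\frac12(f_++f_-)$ and $F_1=\frac12(f_+-f_-)$, with $f_\pm=o(t)$ and $f_\pm'=\kappa/U(x_\pm)$. The function $uF_\rho-\kappa$ vanishes at $V_\pm$ and has Lipschitz constant $o(1)$ in $v$. It is therefore $o(1)|\Pi|$. By (7),
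$$|F_vS_v/\varepsilon|\le o(1)\mathbf 1\,t/\varepsilon\le o(1)\mathbf 1\sqrt{N/\varepsilon}.$$

*For $0\le r\le R$*, the divided difference of $\chi$ at $V_\pm$ is bounded below. Lemma 6 and the argument for Lemma 5(b) show that $F/\varepsilon\to0$ smoothly in $(v,r)$, up to $r=0$. Hence $\mathcal TF-\kappa\to0$ in $C^2$. As it vanishes at $V_\pm$, it is $o(1)|\Pi|$.

*For $\rho>a$*, the definitions and Lemma 6 show that $\mathcal TF-\kappa$ differs from its value at $a$ by $o(1)y$.

This proves (13).

*Step 2: the time spent near $\rho=a$.* We claim that
$$|B_1(z)\cap\{|\rho-a|<s\}|\le C(s+D_z)\qquad(s\ge\varepsilon). \tag{14}$$
We may assume $s\le\frac14$. Let $g$ be the truncation of the identity to $[-1,1]$. Let $\zeta\ge0$ be a cutoff in $B_2(z)$, equal to $1$ on $B_1(z)$. Integrating the divergence of $\zeta\chi(v)g((\rho-a)/s)\,b$ and using (9) and (11) gives
$$\int_{\{|\rho-a|<s\}}\zeta\rho\,\chi(v)(u-\rho H)\le Cs .$$
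On this set $\rho\ge\frac12$ and $\chi(v)(u-\rho H)\ge\frac14-C\mathbf 1-CH^2$. This proves (14).

*Step 3: the integral of $\Gamma$.* We show that $\int_{B_1(z)}\Gamma\le C\sqrt{D_z}$. Take $s=\max(\varepsilon,\sqrt{D_z})$ and split the ball into three parts.

- The set $\{|\rho-a|<s\}$ has measure at most $Cs$. If $s=\sqrt{D_z}$, use $\Gamma\le C$. If $s=\varepsilon$, use $\Gamma^2\le CN/\varepsilon$ and Cauchy–Schwarz.
- On $\{\rho\ge a+s\}$ we have $N\ge cs$. This set has measure at most $CD_z/s\le C\sqrt{D_z}$.
- On $\{\rho\le a-s\}$ we have $\Gamma\le C\sqrt{\varepsilon N}/t$. A dyadic sum using (14) gives $\int\varepsilon/t^2\le C\varepsilon/s\le C$ over this set. Apply Cauchy–Schwarz.

*Step 4: conclusion.* By (9),
$$\nabla[F(v,\rho)]-\kappa n=(\mathcal TF-\kappa)n+F_v\xi-\rho F_\rho Z_n .$$
Apply (13), Step 3 and Cauchy–Schwarz, using $\int\mathbf 1\le C\varepsilon$. ∎

**Proposition 11.** $\displaystyle\Big|\int_T\kappa(\rho)H\Big|\le o(1)D.$

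*Proof. Step 1: a smooth director.* Let $\psi\ge0$ be a fixed mollifier supported in $B_{1/4}$. Let $\mathcal G$ be the set of $\delta$-good points, with $\delta$ small. Take $z\in\mathcal G$, write $X=X(z)$, and let $\nu$ be an optimal direction for $X$. In $C^2(B_{1/2}(z))$,
$$\psi*(b\otimes b)=(\psi*b_\nu^2)\,\nu\otimes\nu+O(\sqrt X),\qquad\psi*b_\nu^2\ge c .$$
The top eigenvalue of this matrix is therefore simple. Its unit eigenvector $q$, defined up to sign independently of $z$, satisfies $q=\pm\nu+O(\sqrt X)$ in $C^2$.

The objects
$$Q=q\otimes q,\qquad Z=q\operatorname{div}q-\partial_qq,\qquad b'=(I-Q)b$$
do not depend on the sign. They are smooth on $\mathcal G+B_{1/2}$. Since $\operatorname{div}Z=(\operatorname{div}q)^2-\operatorname{tr}((\nabla q)^2)$,
$$|Z|\le C\sqrt X,\qquad|\operatorname{div}Z|\le CX\qquad\text{on }B_{1/2}(z). \tag{15}$$

*Step 2: a local identity.* Put $w(\rho)=\kappa(\rho)/\rho$. We have
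$$\rho H=u-n\cdot Mn,\qquad\operatorname{div}b'=u-q\cdot Mq-b\cdot Z-2b'\cdot\partial_qq .$$
Combining these gives
$$\kappa H=\operatorname{div}(wb'+FZ)+\mathcal R_1+\mathcal R_2, \tag{16}$$
where
$$\mathcal R_1=(\kappa n-\nabla F)\cdot Z-F\operatorname{div}Z,$$
$$\mathcal R_2=-w'(\rho)\,n\cdot Mb'+2w\,b'\cdot\partial_qq+w\,(q\cdot Mq-n\cdot Mn).$$
By Lemma 10 and (15),
$$\int_{B_{1/2}(z)}|\mathcal R_1|\le o(1)(X+D_z).$$

For $\mathcal R_2$, let $g=|P_\nu b|+\sqrt X$. Then $|b'|\le Cg$ and $|Mb'|\le C(|MP_\nu|+\sqrt X|M|)\,g$. Writing $n=Qn+b'/\rho$, we also find
$$|q\cdot Mq-n\cdot Mn|\le|M||b'|^2/\rho^2+3|Mb'|/\rho .$$
Hence
$$|\mathcal R_2|\le C\hat\kappa(\rho)\big(|MP_\nu|g+(1+|M|)g^2\big),\qquad\hat\kappa=|w'|+|w|/\rho^2 .$$

Choose $q_1>2$ with $H^1\subset L^{q_1}$, and let $1/q_2=1/2-1/q_1$. Both $\|MP_\nu\|_{L^2}$ and $\|g\|_{L^{q_1}}$ are at most $C\sqrt X$. Hölder's inequality and (11) give
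$$\int_{B_{1/2}(z)}|\mathcal R_2|\le C\,\|\hat\kappa(\rho)\|_{L^{q_2}(B_1(z))}\,X .$$

By Lemma 6, $\hat\kappa$ is bounded on $[0,2]$ and tends to zero locally uniformly on $[0,1)$. A sawtooth field has modulus below $1$ almost everywhere. So, given $\eta>0$, Lemma 8 lets us fix $\delta$ such that $\|\hat\kappa(\rho)\|_{L^{q_2}(B_1(z))}\le\eta$ at every good point, once $\varepsilon$ and $|m|$ are small.

*Step 3: summation.* Let $\zeta$ be the convolution of $\psi$ with the indicator of $\mathcal G$. Then
$$\int_T(1-\zeta+|\nabla\zeta|)\le CD/\delta .$$
Since $|\kappa H|\le o(1)(1+\mathfrak d)$, we have $\int(1-\zeta)|\kappa H|\le o(1)D/\delta$.

Now multiply (16) by $\zeta$ and integrate. As $wb'+FZ=o(1)$ on the support of $\zeta$, the divergence contributes $o(1)D/\delta$. By Step 2 and Proposition 9, the other terms contribute at most
$$(C\eta+o(1))\int_{\mathcal G}(X(z)+D_z)\,dz\le(C\eta+o(1))D .$$
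The constant $C$ does not depend on $\eta$, and $\eta$ is arbitrary. ∎

## 7. Proof of Theorem 1

Propositions 7, 9 and 11 give $\delta_d>0$ such that, for $0<\varepsilon\le\delta_d$ and $|m|\le\delta_d$,
$$E_\varepsilon(v)-e|T|\ge cD\ge c'\int_T\min(1,X) \tag{17}$$
for every smooth $v$ with mean $m$ and $|v|\le2$, on every torus.

**The case $\varepsilon>0$.** A minimizer exists by the direct method, and (17) applies to it by Lemma 2. This proves assertions 1 and 3.

Suppose $E_\varepsilon(v)=e|T|$. Then $v$ is a minimizer, $D=0$ and $X\equiv0$. So $b$ is parallel to a fixed line on each unit ball. Every point is good, so $b$ does not vanish identically on any ball of radius $\frac12$. The line is therefore the same everywhere.

Thus $v$ and $b_\nu$ depend only on $x\cdot\nu$ for one unit vector $\nu$. Extend $S$ oddly in its second variable. Since $\xi=0$,
$$v'=S_v(v,b_\nu)/\varepsilon,\qquad b_\nu'=v-m .$$
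This system is locally Lipschitz, and $(V,\beta)$ also solves it. At a point where $b_\nu>0$ and $N=0$, inequality (7) places $(v,b_\nu)$ on the orbit of $(V,\beta)$. Uniqueness gives $v=V(x\cdot\nu+s)$.

The profile $V$ crosses $m$ exactly twice in a period $p=2\ell$, so $p$ is its minimal period. Hence $\nu\cdot\Lambda\subset p\mathbb Z$. Conversely, every such function has energy $e|T|$.

**The case $\varepsilon=0$.** Fix $|m|\le\delta_d$. By Lemma 3 and Modica–Mortola, the cell energy tends to $(1-m^2)^{2/3}$ as $\varepsilon\to0$.

Given $v\in BV(T;\{\pm1\})$ with mean $m$, apply (17) to a recovery sequence. The corresponding fields $\nabla\varphi$ converge in $H^1$, so
$$E_0(v)-(1-m^2)^{2/3}|T|\ge c'\int_T\min(1,X).$$
This proves assertions 1 and 3.

In the equality case $X\equiv0$. Since $\operatorname{div}b=v-m\ne0$, we have $b\ne0$ almost everywhere. As before, $v$ is one-dimensional, and Lemma 3 identifies it as the stated lamellar profile. That profile attains equality. ∎
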